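# Optimal Rates of Price Discovery in Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many rounds are needed to find approximately clearing prices in a combinatorial auction with $n$ bidders and $m$ items. For general valuations and any fixed accuracy, the answer is $\min\{n,\sqrt m\}$ up to logarithmic factors. The upper bound is attained by a clock auction with randomly discounted item prices, in which each bidder names one bundle per round. The lower bound holds for every pricing scheme, and for every protocol with messages of polynomial length, even in markets that item prices clear. The best previous lower bound for such protocols was $\Omega(\log m/\log\log m)$. We also determine the welfare attainable in $T$ rounds when $n=m$. For general valuations the optimal ratio is $\max\{\sqrt m,m/T^2\}$, up to a factor $m^{o(1)}$. For subadditive valuations it is $\Theta(\sqrt{\log m/\log T})$ when $\log^2m\le T\le m$, so every constant ratio requires polynomially many rounds. For XOS valuations, logarithmically many rounds suffice.

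## 1. Introduction.

An iterative combinatorial auction avoids asking bidders for their exponentially long valuations. It quotes prices, collects bids, and adjusts the prices until demand matches supply. Each round takes time and requires every bidder to reconsider its position, so the number of rounds is a basic measure of the auction's cost.

Abernethy, Lahaie and Telgarsky [2016] bounded this number for auctions based on the subgradient method, under item, polynomial and bundle pricing. They asked for lower bounds that would allow pricing schemes to be compared. Behind their question lies a broader one: how fast can any procedure discover prices, and is an auction as fast as the best procedure? Dobzinski, Nisan and Oren [2014] proposed a model for such questions, in which bidders may send arbitrary messages of polynomial length. In that model, the known methods for finding clearing prices use polynomially many rounds, while the known lower bounds are less than logarithmic.

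We close this gap. The table summarizes the results for $n=m$ and fixed $\varepsilon>0$.

| Valuations | Task | Bound |
|---|---|---|
| General | $(1+\varepsilon)$-approximate prices | $\tilde\Theta(\sqrt m)$ rounds (Theorems 1, 2) |
| General | allocation in $T$ rounds | ratio $m^{\pm o(1)}\max\{\sqrt m,m/T^2\}$ (Theorems 2, 3) |
| Subadditive | prices or allocation in $T$ rounds, $\log^2m\le T\le m$ | ratio $\Theta(\sqrt{\log m/\log T})$ (Theorem 4) |
| XOS | $(1+\varepsilon)$-approximate prices | $O(\log m)$ rounds (Theorem 5) |

The first line is our main result. On markets that item prices can clear, a simple item-price auction has the optimal worst-case rate. Polynomial prices, bundle prices and richer bidding languages can save only logarithmic factors.

The third line concerns markets without complements. There, logarithmically many rounds were known to give a polylogarithmic ratio, and polynomially many were known to give a ratio of 2. We show that polynomially many rounds are necessary for any constant ratio. This separates subadditive from XOS valuations exponentially, although their optimal ratios with unlimited rounds, 2 and $e/(e-1)$, are close.

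Both lower bounds come from one construction. Each bidder assembles its bundle by a sequence of binary choices. At each step one of the two options is scarce, but the bidder cannot tell which without hearing from others. A round of communication resolves only logarithmically many steps. The matching auction rests on a property of random discounts: whenever a bid is likely to lose, the bidder's expected utility falls by a definite amount, however many nearly tied bundles it has.

Section 2 gives the model and Section 3 recalls the duality between allocation and pricing. Section 4 presents the auction. Sections 5 and 6 treat general and subadditive valuations, and Section 7 concludes. The main text outlines the arguments, and the appendices contain the full proofs.

**Related work.** Clearing item prices can be found with polynomially many demand queries [Nisan and Segal 2006; Blumrosen and Nisan 2009]. Cutting-plane methods use a number of rounds nearly linear in $m$ [Paes Leme and Wong 2017].

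For subadditive bidders, Dobzinski et al. [2014] obtain ratio $\tilde O(Tm^{1/(T+1)})$ in $T$ rounds. Assadi [2017] proves a lower bound of $\Omega(m^{1/\Theta(T)}/T)$, even for XOS bidders. His bound shows that a constant ratio needs $\Omega(\log m/\log\log m)$ rounds. For general valuations, Dobzinski, Ron and Vondrák [2022] prove a nearly linear lower bound on the ratio of one-round protocols. Matching markets with short messages are treated by Alon et al. [2015] and Braverman and Oshman [2017]. Mehra, Mukhopadhyay and Shah [2026] show that a constant-factor matching, with $O(n)$ demand queries per round, takes $\tilde\Theta(\sqrt n)$ rounds deterministically and $\Theta(\log n/\log\log n)$ rounds with randomness. Our lower bounds allow both randomness and arbitrary messages.

Several of our tools are borrowed. Hiding a useful bundle among decoys that share scarce items is an idea of Dobzinski et al. [2014]. Round elimination is due to Miltersen et al. [1998], and was brought to auctions by Alon et al. [2015] and Assadi [2017]. Set-cover valuations are a standard source of hard subadditive examples [Feige 2009]. Our auction uses multiplicative price updates as in Garg and Könemann [2007], the exponential perturbations of Kalai and Vempala [2005], and a square-root balance in the spirit of Hopcroft and Karp [1973]. Dobzinski et al. [2014] had used random tie-breaking to speed up auctions for unit-demand bidders. The sources of the procedures in Section 6 are given there.

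## 2. The formal model.

A seller offers the items $[m]$ to the bidders $[n]$. Bidder $i$ has a private monotone valuation $v_i:2^{[m]}\to\mathbf R_+$ with $v_i(\emptyset)=0$. A valuation is *subadditive* if $v(S\cup S')\le v(S)+v(S')$. It is *XOS* if it is a maximum of nonnegative additive functions, called clauses. Submodular valuations are XOS, and XOS valuations are subadditive. Bidders follow the prescribed procedure; we do not consider incentives.

**Notation.** For $p\in\mathbf R^m$ we write $p(S)=\sum_{j\in S}p_j$. We set $V=\max_i v_i([m])$ and assume $V>0$. The notations $\tilde O$ and $\tilde\Theta$ hide factors polylogarithmic in $nm$.

**Protocols.** In each round of a protocol, all bidders simultaneously broadcast messages of $B$ bits. A message may depend on the sender's valuation, on all earlier messages, and on public and private randomness. After $T$ rounds the seller computes an output from the messages and the public randomness. Computation is unrestricted. A protocol is *polynomial* if $B$ is polynomial in $n$ and $m$. When our protocols ask for values, we assume these are integers of polynomial length.

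Any auction in which each bidder names one bundle per round is a protocol with $B=m$. This holds for every pricing scheme, including personalized bundle prices, because the bidders can compute the quoted prices from the history.

## 3. Allocation and pricing.

An *allocation* is a list of disjoint bundles $(S_1,\dots,S_n)$. Let $\mathrm{OPT}$ be the largest welfare $\sum_i v_i(S_i)$ of an allocation. A *fractional allocation* is a vector $\lambda\ge0$ with
$$\sum_S\lambda_i(S)\le1\quad(i\in[n]),\qquad \sum_i\sum_{S\ni j}\lambda_i(S)\le1\quad(j\in[m]).$$
Its value is $\mathrm{val}(\lambda)=\sum_{i,S}\lambda_i(S)v_i(S)$. Let $W$ be the largest such value. Then $V\le\mathrm{OPT}\le W\le mV$.

General prices assign a real number $p_i(S)$ to each bidder and bundle, with $p_i(\emptyset)=0$. We measure them by the objective of Abernethy et al. [2016], the sum of the bidders' and the seller's indirect utilities:
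$$\mathscr D(p)=\sum_i u_i(p)+\max_{(S_1,\dots,S_n)}\sum_ip_i(S_i),\qquad u_i(p)=\max_S\{v_i(S)-p_i(S)\}.$$
For item prices $p\in\mathbf R^m_+$, the seller's term is $p([m])$. We use two known facts.

- **Duality** [Bikhchandani and Mamer 1997; Bikhchandani and Ostroy 2002]. All prices satisfy $\mathscr D(p)\ge\mathrm{OPT}$, with equality exactly when they clear the market. The minimum of $\mathscr D$ over item prices is $W$. Thus item prices can clear the market if and only if $W=\mathrm{OPT}$.
- **Rounding** [Feige 2009]. A fractional allocation $\lambda$ can be rounded without further access to the valuations. The expected welfare is at least $\mathrm{val}(\lambda)/2$ for subadditive bidders, and at least $(1-1/e)\mathrm{val}(\lambda)$ for XOS bidders.

For $\alpha\ge1$, prices are *$\alpha$-approximate* if $\mathscr D(p)\le\alpha W$. A fractional allocation is *$\alpha$-approximate* if its value is at least $\mathrm{OPT}/\alpha$. When $W=\mathrm{OPT}$, prices are $(1+\varepsilon)$-approximate exactly when the bidders and the seller together forgo at most $\varepsilon\,\mathrm{OPT}$ by accepting an efficient allocation at those prices.

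A protocol *achieves ratio $\alpha$ with probability $\delta$* on a class of markets if it solves one of these two tasks with probability at least $\delta$ on every market in the class. Our lower bounds apply to either task. Most of our upper bounds solve both, by producing item prices $p$ and a fractional allocation $\lambda$ with $\mathscr D(p)\le\alpha\,\mathrm{val}(\lambda)$.

## 4. Iterative auction.

The auction has a step size $\eta\in(0,1/4]$, a tolerance $\beta\in(0,m]$ and a reserve price $\rho\ge\beta V/m$. Like the auctions of Abernethy et al., it takes $V$ as known. Set
$$L=\lceil\log_{1+\eta}(2m/\beta)\rceil,\qquad K=\lceil L/\eta\rceil,\qquad b=\ln(8Kn^2m),\qquad \sigma=\eta\rho/b.$$

> Set $p_j=\rho$ for every item. In each phase $k=1,\dots,K$, make all bidders active, and repeat the following round while some bidder is active.
>
> 1. Each active bidder $i$ is quoted the item prices $p_j-\sigma\xi_{ij}$, where the $\xi_{ij}$ are fresh independent exponential variables of mean 1.
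> 2. Each active bidder bids on a utility-maximizing bundle, possibly empty.
> 3. The seller scans the bids in uniformly random order. It accepts each bid that is disjoint from the bids already accepted in this round. Accepted bidders become inactive.
> 4. The price of each item in an accepted bid is multiplied by $1+\eta$.
>
> At the end of the phase, record $p^k=p$ and lower each $p_j$ to $\max\{\rho,p_j/(1+\eta)\}$.
>
> Return $\bar p=\frac1K\sum_kp^k$ and the vector $\lambda$ that gives each accepted bid weight $1/(K+L)$.
>
> *Fig. 1. Clock auction with random discounts.*

The right reserve price depends on $W$, so we search for it. Put
$$J_0=1+2\sqrt{2mb/(\beta\eta)},\qquad T_0=\lceil16KJ_0(1+\ln(1+nJ_0))\rceil .$$
The full auction runs Figure 1 with $\rho=2^r\beta V/m$ for $r=0,1,\dots,\lfloor\log_2m\rfloor$ in turn. It abandons a run after any round in which some $\xi_{ij}$ exceeds $b$, or if the run is unfinished after $T_0$ rounds. It returns the output of the first run that is not abandoned.

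**Theorem 1.** *For arbitrary valuations, each of the following holds with probability at least $3/4$.*

*(a) Let $0<\varepsilon\le1$ and $\eta=\beta=\varepsilon/8$. The auction returns item prices $\bar p$ and a fractional allocation $\lambda$ with $\mathscr D(\bar p)\le(1+\varepsilon)\mathrm{val}(\lambda)$, within*
$$O\big(\varepsilon^{-3}\min\{n,\sqrt m\}\log^4(2nm/\varepsilon)\big)\ \text{rounds}.$$

*(b) Let $5\le\alpha\le m$, $\eta=1/4$ and $\beta=\alpha/2$. The auction returns $\alpha$-approximate item prices within $O(\sqrt{m/\alpha}\,\log^4(2nm))$ rounds.*

Accuracy follows from the usual accounting for multiplicative updates. The main task is to bound the length of a phase. Call a bid high if it gives its bidder utility at least $W/\sqrt m$. The accepted bids form a scaled fractional allocation, so only about $\sqrt m$ high bids per phase can be accepted. A bidder whose low bids keep being rejected loses about $\sigma\approx W/m$ in expected utility per round. That too can continue for only about $\sqrt m$ rounds.

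**Implementation.** Bidders never report values, and the seller solves no winner determination problem. The public prices ascend within each phase. The discounts can also be viewed as an additive random utility term, with all bidders facing the same public prices.

## 5. General valuations.

For the rest of the paper, let $\kappa=\lceil4+6\log_2B\rceil$.

**Theorem 2.** *Let $B\ge m$ and $\alpha\ge1$. Consider the markets with $n$ bidders, $m$ items and $\{0,1\}$-valued valuations that item prices can clear. If a $T$-round protocol with $B$-bit messages achieves ratio $\alpha$ on these markets with probability $1/B$, then*
$$T+2>\frac1{16\kappa}\min\Big\{\frac n\alpha,\sqrt{\frac m\alpha}\Big\}.$$

Theorems 1 and 2 give the rate $\tilde\Theta(\min\{n,\sqrt m\})$ for every fixed $\alpha>1$. When $n\ge\sqrt{\alpha m}$, they also give the rate $\tilde\Theta(\sqrt{m/\alpha})$ for prices at growing $\alpha$. The dependence on $B$ is only logarithmic. For $n=m$, polynomially many rounds are needed even if messages have $2^{m^{0.49}}$ bits.

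In the hard market, the items form $H$ levels. Each bidder wants one item from every level and chooses these by walking down a private binary tree. Each node offers two items, and the choice determines the next node. Along one hidden path, every node offers a scarce item common to all bidders and an item reserved for this bidder. Leaving the path uses a scarce item, so at most $H$ bidders can do so.

Each tree, viewed alone, is uniformly random. A bidder therefore cannot tell which of the $2^\kappa$ subtrees below its current position matters, and a message of $B$ bits says almost nothing about that subtree. About $H/\kappa$ rounds are needed to learn what lies at the end of the path. With about $\alpha H$ bidders, the construction uses about $\alpha H^2$ items.

Theorem 1 gives a fractional allocation. For integral allocations there is a second obstacle: for fixed $\delta>0$, ratio $m^{1/2-\delta}$ requires superpolynomial communication regardless of the number of rounds [Nisan 2002]. The next result matches the larger of these two lower bounds.

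**Theorem 3.** *For every $T\ge1$ there is a polynomial protocol with $T+1$ rounds that, for arbitrary valuations and with probability at least $3/4$, finds an integral allocation with ratio*
$$O\big(\max\{\sqrt m,\ m/T^2\}\log^4(2nm)\big).$$

In particular, for $n=m$ the ratio $\tilde O(\sqrt m)$ takes $\tilde\Theta(m^{1/4})$ rounds. The protocol uses random discounts to compute a maximal packing of bundles of size at most $s$ in $\tilde O(s)$ rounds.

## 6. Subadditive valuations.

**Theorem 4.** *(a) Let $B\ge M\ge2$. Suppose a $T$-round protocol with $B$-bit messages achieves ratio $\alpha$ with probability $1/B$ on subadditive markets with $M$ bidders and $M$ items. Then*
$$\alpha>\frac18\sqrt{\frac{\log M}{\log((T+1)\kappa+1)}}.$$

*(b) Let $n\ge2$ and $T\ge16\ln n$. For subadditive bidders, a deterministic polynomial $T$-round protocol finds item prices $p$ and a fractional allocation $\lambda$ with*
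$$\mathscr D(p)\le O\bigg(1+\sqrt{\frac{\log n}{\log(T/(8\ln n))}}\bigg)\mathrm{val}(\lambda).$$

Rounding loses only a factor of 2. Hence, for $\log^2M\le T\le M$, the best ratio of a polynomial protocol is $\Theta(\sqrt{\log M/\log T})$, both for prices and for integral allocations. Every constant ratio $\alpha$ needs $M^{\Omega(1/\alpha^2)}$ rounds. For all sufficiently large constants $\alpha$, $M^{O(1/\alpha^2)}$ rounds suffice.

The lower bound uses the same trees. The difficulty is that losing one part of a bundle cannot destroy the rest of its subadditive value. We therefore index the items of a bundle by $k$-tuples of levels. A wrong turn at level $d$ makes every item whose tuple contains $d$ scarce. We arrange that the remaining items are worth at most 1, while the whole bundle is worth at least $k+1$. This takes $H^{O(k^2)}$ items, which explains the square root.

The upper bounds exchange the roles of prices and quantities, as in the planning method of Kornai and Lipták [1965].

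> In round $t=1,\dots,T$:
>
> 1. The seller sets quotas $x^t_{ij}>0$ with $\sum_ix^t_{ij}=1$ for every item $j$.
> 2. Bidder $i$ finds a lottery $\lambda_i^t$ over bundles that maximizes its expected value, subject to using each item $j$ with probability at most $x^t_{ij}$.
> 3. Bidder $i$ reports this lottery and an optimal dual solution $(u_i^t,g_i^t)\in\mathbf R_+\times\mathbf R^m_+$.
> 4. The seller computes $\pi_j^t=\sum_ix^t_{ij}g^t_{ij}$ for every item.
>
> Return $\lambda=\frac1T\sum_t\lambda^t$.
>
> *Fig. 2. Quota procedure.*

Write $\bar u_i$ and $\bar\pi_j$ for averages over the rounds. Linear programming duality gives
$$v_i(S)\le u_i^t+g_i^t(S)\ \text{ for all }i,t,S,\qquad \mathrm{val}(\lambda)=\sum_i\bar u_i+\sum_j\bar\pi_j.\tag{1}$$
The messages have polynomial length. The dual constraints do not involve the quotas, so an optimal vertex has polynomially many bits. A basic optimal lottery uses at most $m+1$ bundles. The bidder sends these bundles and their values, and the seller recomputes optimal weights.

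For Theorem 4(b), the quotas follow a damped proportional response rule [Wu and Zhang 2007], which is also the Soft-Bayes update of Orseau et al. [2017]. The proof combines the dual solutions of a few randomly chosen rounds. For XOS bidders, the multi-scale experts method of Bubeck et al. [2017] gives much more.

**Theorem 5.** *For XOS bidders and $0<\varepsilon\le1$, a deterministic polynomial protocol with $O(\varepsilon^{-2}\log(2nm))$ rounds finds item prices $p$ and a fractional allocation $\lambda$ with $\mathscr D(p)\le(1+\varepsilon)\mathrm{val}(\lambda)$.*

Rounding gives ratio $(1+\varepsilon)e/(e-1)$. The constant $e/(e-1)$ is optimal for polynomial communication [Dobzinski, Nisan and Schapira 2010]. For $n=m$ and fixed $\varepsilon$, the number of rounds is optimal up to a factor $O(\log\log m)$ [Assadi 2017].

## 7. Conclusion.

In markets that item prices can clear, price discovery takes about $\min\{n,\sqrt m\}$ rounds in the worst case, and a clock auction attains this rate. Polynomially many rounds remain necessary for a constant ratio with subadditive bidders. For XOS bidders the number becomes logarithmic.

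Our bounds concern relative error against the benchmark $W$. When item prices cannot clear the market, richer prices can bring $\mathscr D$ below $W$, and we have not determined how fast they can approach their own optimum. We have also not optimized the dependence on $\varepsilon$ in Theorem 1.

# APPENDIX

## A. Deferred proofs.

The proofs use three lemmas from Appendix B, which also defines the random forest behind both lower bounds.

### Proof of Theorem 1.

Fix a run. Call a round *good* if all its discounts satisfy $\xi_{ij}\le b$. Since $p_j\ge\rho$, each price quoted in a good round lies between $(1-\eta)p_j$ and $p_j$.

**Feasibility.** Consider an initial segment of good rounds. Each price has the form $\rho(1+\eta)^\ell$ with $\ell\ge0$ an integer. An item in an accepted bid has $(1-\eta)p_j\le V$, so its raised price is at most $2V$. Thus $\ell\le L$ throughout. The exponent rises by one with each acceptance and falls by at most one per phase. Each item therefore lies in at most $K+L$ accepted bids, and each bidder has at most $K$. Hence $\lambda$ is feasible, and the total value $A$ of the accepted bids satisfies
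$$A\le(K+L)W\le2KW.\tag{2}$$

**Accuracy.** Suppose the run finishes with all rounds good. Let $P$ be the total public price of the accepted bids, each evaluated when it was placed. Let $y_k=p^k([m])$ and $y_0=m\rho$.

Phase $k$ starts with total price at most $(y_{k-1}+\eta m\rho)/(1+\eta)$. Accepting $S$ raises the total price by $\eta\,p(S)$. Summing over phases and using $y_K\ge y_0$ gives
$$\sum_{k=1}^Ky_k\le(1+\eta)P+Km\rho.$$

Suppose bidder $i$ has $S$ accepted in phase $k$ at public prices $p$. Its quoted prices were at most $p^k$, so
$$0\le u_i(p^k)\le v_i(S)-(1-\eta)p(S).$$
Summing shows that $(1-\eta)P\le A$ and
$$\sum_k\mathscr D(p^k)\le A+2\eta P+Km\rho\le\frac{1+\eta}{1-\eta}A+Km\rho.$$
Now $A=(K+L)\mathrm{val}(\lambda)\le(1+\eta)K\,\mathrm{val}(\lambda)$, and $\mathscr D$ is convex. Therefore
$$\mathscr D(\bar p)\le\frac{(1+\eta)^2}{1-\eta}\mathrm{val}(\lambda)+m\rho.\tag{3}$$

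**Number of rounds.** Ignore the cutoff $T_0$. Let $\tau$ be the number of rounds until the run finishes or completes a round that is not good. Every round accepts a bid, so $\tau\le Kn$. By a union bound, all rounds are good with probability at least $1-Kn^2me^{-b}=7/8$.

Put $\Lambda=\sqrt{\sigma W}$ and $J=1+2\Lambda/\sigma$. Call a bid *high* if its utility at the quoted prices is at least $\Lambda$, and *low* otherwise. Let $\chi_t$ be the expected fraction of high bids in round $t$, given the earlier rounds.

The first bid scanned is accepted, and it is high with probability $\chi_t$. In a good round, a high bid has value at least $\Lambda$. Only the last round can fail to be good, so (2) gives
$$\mathbf E\sum_{t\le\tau}\chi_t\le2KW/\Lambda+1\le2KJ.\tag{4}$$

For the low bids, define $G_i(p)=\mathbf E_\xi\min\{u_i(p-\sigma\xi),\Lambda\}$. This function is nonincreasing in $p$. Give bidder $i$ the potential $1+2G_i(p)/\sigma\in[1,J]$ while it is active, and 0 afterwards.

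Fix a round and an active bidder $i$. Condition on the history, the scanning order and the other bidders' discounts. This fixes the set $Z$ of items accepted before $i$ is scanned, and leaves $\xi_i$ with its original law. The bid of $i$ is rejected exactly when it meets $Z$. The prices $p'$ after the round satisfy $p'\ge p+\sigma\mathbf 1_Z$, since $\eta\rho\ge\sigma$. So the potential of $i$ falls by at least
$$\mathbf 1[i\text{ is accepted}]+\frac2\sigma\big(G_i(p)-G_i(p+\sigma\mathbf 1_Z)\big).$$
By Lemma B.1, the second term is at least the probability that the bid is low and rejected. The expected fall is thus at least the probability that the bid is low.

Let $\Psi$ and $\Psi'$ be the total potential before and after round $t$. At least $\Psi/J$ bidders are active, so the conditional expectation of $\Psi-\Psi'$ is at least $(1-\chi_t)\Psi/J$. Since $\Psi\ge1$ and $\Psi\ge\Psi'$,
$$\ln(1+\Psi)-\ln(1+\Psi')\ge\frac{\Psi-\Psi'}{2\Psi}.$$
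Within a phase, $\ln(1+\Psi)$ falls by at most $\ln(1+nJ)$. Hence
$$\mathbf E\sum_{t\le\tau}(1-\chi_t)\le2KJ\ln(1+nJ).$$
Adding (4) gives $\mathbf E\tau\le2KJ(1+\ln(1+nJ))$.

**Choice of reserve.** Let $r^*=\lfloor\log_2(W/V)\rfloor$. In run $r^*$ we have $W/\sigma\le2mb/(\beta\eta)$, so $J\le J_0$. By Markov's inequality, $\tau>T_0$ has probability at most $1/8$. Thus, with probability at least $3/4$, the auction returns the output of a run $r\le r^*$. Such a run has $m\rho\le\beta W$.

In case (a), we substitute $W\le\mathscr D(\bar p)$ in (3) and obtain
$$\mathscr D(\bar p)\le\Big(\frac{1+\eta}{1-\eta}\Big)^2\mathrm{val}(\lambda)\le(1+\varepsilon)\mathrm{val}(\lambda).$$
In case (b), (3) gives $\mathscr D(\bar p)\le(25/12+\alpha/2)W\le\alpha W$. The auction uses at most $(1+\log_2m)\min\{Kn,T_0\}$ rounds, which gives both stated bounds. ∎

### Proof of Theorem 2.

Suppose the inequality fails, and put $H=(T+1)\kappa+1$. Then $16H\le\min\{n/\alpha,\sqrt{m/\alpha}\}$. Let $N$ be the least power of two with $N\ge8\alpha H$. We have
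$$N\le n,\qquad HN\le m,\qquad \nu:=N-1\ge7\alpha H.$$

Draw a forest of height $H$ over a group $\Gamma$ of order $N$. The items are the pairs in $[H]\times\Gamma$. Each leaf $z$ of bidder $i$ defines the bundle $\{(d,a^i_d(z)):d\in[H]\}$. Set $v_i(S)=1$ if $S$ contains one of these bundles, and $v_i(S)=0$ otherwise. Pad the market with worthless items and bidders of zero valuation.

If $\theta=1$, the planted bundles are disjoint by (F1), so $\mathrm{OPT}=W=\nu$.

If $\theta=0$, every leaf bundle contains some item $(d,h_d)$, by (F2). Pricing these $H$ items at 1 and the rest at 0 shows that $W\le H$. We claim that $\mathrm{OPT}=H$ with probability at least $5/7$, in which case these prices clear the market.

Condition on $h$ and the planted leaves. We build disjoint bundles for the targets $d=H,H-1,\dots,1$, using a new bidder for each attempt. For target $d$, bidder $i$ follows its planted path through the levels before $d$ and then takes $(d,h_d)$. At the later levels, it tries to avoid all items in the bundles already built.

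No conflict occurs at a level $d'\le d$, because the earlier bundles use items $(d',h_{d'}+i')$ with $i'\notin\{0,i\}$. In particular, target $H$ always succeeds. For $d<H$, the bidder enters a uniformly random subtree that has not been examined. At most a fraction $H/N\le1/8$ of each level is in use. Let $\phi_\ell$ be the probability that a random subtree on the last $\ell$ levels has no path avoiding the used items. Then
$$\phi_1\le\tfrac18,\qquad \phi_{\ell+1}\le\tfrac14+\phi_\ell^2,$$
since failure requires that one of the root's two items is used or that both its subtrees fail. Thus $\phi_\ell\le1/2$ for all $\ell$.

Each attempt succeeds with conditional probability at least $1/2$. The number of attempts needed is therefore dominated by a variable of mean $2H$. It exceeds $\nu\ge7H$ with probability at most $2/7$, which proves the claim.

Lemma B.3 with $U=\nu$ now gives a contradiction. ∎

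### Proof of Theorem 3.

The first round determines $V$. Fix an optimal allocation. Its bundles of value below $V/(2m)$ contribute at most $\mathrm{OPT}/2$. Group the others by value in $[w,2w)$ and size in $(s/2,s]$, where $V/w$ and $s$ are powers of two. There are $O(\log^2(2m))$ groups. So some group consists of $k$ bundles with
$$kw=\Omega(\mathrm{OPT}/\log^2(2m)),\qquad k\le2m/s.$$

For each pair $(w,s)$, run a separate copy of the following process for $T$ rounds, all in parallel. A bundle is *available* to bidder $i$ if it has at most $s$ items, all unsold, and $v_i$ values it at $w$ or more. An active bidder with no available bundle becomes inactive. Every other active bidder draws fresh exponential variables $\xi_{ij}$ and bids on the available bundle maximizing $\xi_i(S)$. The seller scans the bids in a fixed order and sells each bundle whose items are still unsold. Winners become inactive. The output is the allocation of the copy that maximizes $w$ times the number of winners.

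Consider the pair $(w,s)$ chosen above. Let $G_i$ be the expected maximum of $\xi_i(S)$ over the available bundles and the empty bundle. Then $G_i\le s(1+\ln m)$. Give bidder $i$ the potential $1+2G_i$ while it is active, and 0 afterwards.

Condition on the set $Z$ sold earlier in the same round, which is independent of $\xi_i$. Removing $Z$ lowers $G_i$ at least as much as charging 1 for each of its items. Lemma B.1, with $\sigma=1$ and $\Lambda=\infty$, shows that $2G_i$ falls by at least the probability of rejection. The potential therefore falls by at least 1 in expectation in each active round.

From any history, the expected remaining active time of a bidder is thus at most $J=1+2s(1+\ln m)$. Apply Markov's inequality to successive blocks of $\lceil2J\rceil$ rounds. With probability at least $3/4$, all bidders are inactive after $T_s=\lceil2J\rceil\lceil\log_2(4n)\rceil$ rounds.

If all bidders are inactive, each of the $k$ optimal bundles belongs to a winner or meets a sold bundle. There are then at least $\max\{1,k/(s+1)\}\ge k/(2\sqrt m)$ winners. This settles the case $T\ge T_s$.

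If $T<T_s$ and some bidder is still active, every round has produced a winner. In this case $s=\Omega(T/\log^2(2nm))$, so $k$ exceeds the number of winners by a factor of at most
$$\frac{2m}{sT}=O\Big(\frac{m\log^2(2nm)}{T^2}\Big).$$
Each winner has value at least $w$, and the theorem follows. ∎

### Proof of Theorem 4(a).

Put $H=(T+1)\kappa+1$ and $k=\lfloor\frac12\sqrt{\log M/\log H}\rfloor$. It suffices to show $\alpha>(k+1)/4$, so assume $k\ge1$ and $\alpha\le(k+1)/4$. Since $\kappa\ge\log_2M\ge k$, we have $H\ge k+1$.

Let $q$ be the least power of two with $q\ge2kH^k$. Then $q<4kH^k\le H^{k+2}$. Let $\Gamma=(\mathbf F_2^{\log_2q})^k$, and regard its elements as having $k$ blocks. Draw a forest of height $H$ over $\Gamma$, with $N=q^k$ and $\nu=N-1$.

The items are the pairs $(\mathbf d,y)\in[H]^k\times\Gamma$. Their number is $H^kN\le H^{k(k+3)}\le H^{4k^2}\le M$. Pad the market as before.

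For $X\subseteq[H]^k$, let $\varphi(X)$ be the least number of *pieces* needed to cover $X$. A piece is either a single tuple or one of the sets
$$A_d=\{\mathbf d:\ d\text{ does not occur in }\mathbf d\},\qquad d\in[H].$$
The function $\varphi$ is monotone and subadditive.

We check that $\varphi([H]^k)\ge k+1$. A cover by single tuples needs $H^k\ge k+1$ pieces. Suppose a cover uses the sets $A_d$ for $d\in C$, where $1\le|C|\le k$. These miss all $k!$ orderings of any $k$-set containing $C$. So the cover has at least $1+k!\ge k+1$ pieces.

For a bidder $i$, a leaf $z$ and a tuple $\mathbf d=(d_1,\dots,d_k)$, let $y^i(\mathbf d,z)\in\Gamma$ have as its $r$-th block the $r$-th block of $a^i_{d_r}(z)$. Define $h_{\mathbf d}$ in the same way from $h_{d_1},\dots,h_{d_k}$. Set
$$v_i(S)=\max_z\ \varphi\big(\{\mathbf d:(\mathbf d,y^i(\mathbf d,z))\in S\}\big).$$
This is a maximum of monotone subadditive functions, so it is monotone and subadditive.

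If $\theta=1$, then (F1) gives $y^i(\mathbf d,z^i)=h_{\mathbf d}+i$ for every $\mathbf d$. These items are distinct for distinct bidders, so $\mathrm{OPT}\ge(k+1)\nu$.

If $\theta=0$, call $(\mathbf d,y)$ *scarce* when $y$ and $h_{\mathbf d}$ agree in some block. There are at most $H^k\cdot kN/q\le N/2\le\nu$ scarce items. By (F2), each leaf $z$ has a level $d$ with $a^i_d(z)=h_d$. For every $\mathbf d\notin A_d$, the item $(\mathbf d,y^i(\mathbf d,z))$ is then scarce. Covering with $A_d$ and single tuples gives
$$v_i(S)\le1+|\{\text{scarce items in }S\}|.$$
Price the scarce items at 1 and the rest at 0. Each of the $\nu$ bidders has utility at most 1, so $W\le2\nu$.

Lemma B.3 with $U=(k+1)\nu\le H^kN\le B$ gives a contradiction. ∎

### Proof of Theorem 4(b).

Put
$$\eta=\frac{\ln n}T,\qquad \zeta=\frac1{8\eta}\ge2,\qquad r=\max\Big\{2,\Big\lceil2\sqrt{\ln n/\ln\zeta}\Big\rceil\Big\}.$$
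Note that $r+1\le T$. Let $R^t_{ij}=g^t_{ij}/\pi^t_j$, with $R^t_{ij}=1$ if $\pi_j^t=0$. Run Figure 2 with
$$x^1_{ij}=\frac1n,\qquad x^{t+1}_{ij}=x^t_{ij}\,\frac{1+\eta R^t_{ij}}{1+\eta}.$$
The quotas for each item remain positive and sum to 1.

Fix $i$ and $j$, and drop these subscripts. Since $x^{T+1}\le1$,
$$\sum_t\ln(1+\eta R^t)\le\ln n+\eta T=2\eta T=2\ln n.\tag{5}$$
For $0<y\le1/\eta$ we have $\ln(1+\eta y)\ge\eta y/2$. So at most $4T/y$ rounds have $R^t>y$.

Let $C$ be a uniformly random set of $r+1$ rounds. For $t\in C$, put $Y_t=\min_{t'\in C\setminus\{t\}}R^{t'}$. Given $t\in C$, the other members form a uniform $r$-subset of $T-1\ge T/2$ rounds. Hence
$$\Pr[Y_t>y\mid t\in C]\le(8/y)^r\qquad(0<y\le1/\eta).$$
Also, (5) gives $(1+\eta Y_t)^r\le n^2$, so $Y_t\le n^{2/r}/\eta$ always. Integrating the tail,
$$\mathbf E[Y_t\mid t\in C]\le8+\int_8^\infty(8/y)^2\,dy+(8\eta)^r\frac{n^{2/r}}\eta=16+8\zeta^{-(r-1)}n^{2/r}\le24.$$
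The last step uses $(r-1)\ln\zeta\ge(r/2)\ln\zeta\ge(2/r)\ln n$.

The round $t\in C$ with the smallest $R^t$ has $g^t=R^t\pi^t\le Y_t\pi^t$. Therefore
$$\mathbf E\min_{t\in C}g^t\le\mathbf E\sum_{t\in C}Y_t\pi^t\le24(r+1)\bar\pi.\tag{6}$$

Now fix a bidder $i$ and a bundle $S$. Split $S$ into $r+1$ parts by assigning each item $j$ to a round $t\in C$ that minimizes $g^t_{ij}$. Subadditivity and (1) give
$$v_i(S)\le\sum_{t\in C}u_i^t+\sum_{j\in S}\min_{t\in C}g^t_{ij}.$$
Set $p_j=24(r+1)\bar\pi_j$. Taking expectations and using (6) gives $v_i(S)\le(r+1)\bar u_i+p(S)$. Thus $u_i(p)\le(r+1)\bar u_i$. By (1), $\mathscr D(p)\le24(r+1)\mathrm{val}(\lambda)$. ∎

### Proof of Theorem 5.

One round determines $V$. Put $\eta=\varepsilon/11$, $\ell=\ln(4nm)$ and $T=\lceil\ell/\eta^2\rceil$. The *scales* are the numbers $s=2^{-r}V$ for $0\le r\le\lceil\log_2m\rceil$. There are at most $2\ell$ scales, and $Z=\sum_s1/s$ lies in $[m/V,4m/V]$.

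Fix an item $j$ and drop its subscript. Keep a probability vector $w^t$ on pairs $(i,s)$, starting from $w^1_{is}=1/(nZs)$. Run Figure 2 with quotas $x^t_i=\sum_sw^t_{is}$ and the update
$$\tilde w_{is}=w^t_{is}\exp\big(\eta\min\{g^t_i,s\}/s\big),\qquad w^{t+1}_{is}=\tilde w_{is}\exp(-\eta\gamma^t/s).$$
Here $\gamma^t$ is the unique number for which $w^{t+1}$ sums to 1.

Let $\Phi^t=\sum_{i,s}s\,w^t_{is}$, so that $\Phi^1\le2\ell V/m$. We have
$$\sum_{i,s}s(\tilde w_{is}-w^t_{is})\le(e^\eta-1)\pi^t\le\eta(1+\eta)\pi^t,$$
$$\sum_{i,s}s(\tilde w_{is}-w^{t+1}_{is})=\sum_{i,s}s\,w^{t+1}_{is}\big(e^{\eta\gamma^t/s}-1\big)\ge\eta\gamma^t.$$
Subtracting and summing over $t$ gives $\sum_t\gamma^t\le(1+\eta)\sum_t\pi^t+\Phi^1/\eta$. Since $w^1_{is}\ge e^{-\ell}$ and $w^{T+1}_{is}\le1$, we also have
$$\sum_t\min\{g_i^t,s\}\le\sum_t\gamma^t+s\ell/\eta.$$
Every $c\in[0,V]$ has a scale $s$ with $c\le s\le2c+V/m$. Restoring the subscript $j$, we conclude that
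$$\frac1T\sum_t\min\{g^t_{ij},c\}\le(1+\eta)\bar\pi_j+2\eta c+3\eta V/m.\tag{7}$$

Fix $i$ and $S$, and let $(c_j)$ be a clause of $v_i$ with $c(S)=v_i(S)$. Applying (1) to the bundle $\{j\in S:c_j>g^t_{ij}\}$ gives
$$v_i(S)\le u^t_i+\sum_{j\in S}\min\{g^t_{ij},c_j\}.$$
Average over $t$ and apply (7). With
$$p_j=\frac{(1+\eta)\bar\pi_j+3\eta V/m}{1-2\eta},$$
this gives $(1-2\eta)u_i(p)\le\bar u_i$. By (1), $(1-2\eta)\mathscr D(p)\le(1+\eta)\mathrm{val}(\lambda)+3\eta V$. Since $V\le\mathscr D(p)$,
$$\mathscr D(p)\le\frac{1+\eta}{1-5\eta}\mathrm{val}(\lambda)\le(1+\varepsilon)\mathrm{val}(\lambda).\qquad∎$$

## B. Technical lemmas.

The first lemma measures the effect of a price increase on a bidder who receives exponential discounts. The other two concern the random forest.

**Lemma B.1.** *Let $v$ be a real function on a nonempty family of bundles. Let $\sigma>0$ and $\Lambda\in(0,\infty]$, and let $\xi_1,\dots,\xi_m$ be independent exponential variables of mean 1. For $p\in\mathbf R^m$, put*
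$$U(p)=\max_S\{v(S)-p(S)+\sigma\xi(S)\},\qquad G(p)=\mathbf E\min\{U(p),\Lambda\}.$$
*Let $S(p)$ be the almost surely unique maximizer. Then, for every $Z\subseteq[m]$,*
$$G(p)-G(p+\sigma\mathbf 1_Z)\ge\frac\sigma2\Pr[U(p)<\Lambda,\ S(p)\cap Z\ne\emptyset].$$

*Proof.* Put $p_t=p+t\sigma\mathbf 1_Z$ for $t\in[0,1]$. Let $E_t(S)$ be the set of $\xi$ for which $S$ is the unique maximizer at $p_t$ and $U(p_t)<\Lambda$.

Replace $(p,\xi)$ by $(p_t,\xi+t\mathbf 1_{S\cap Z})$. This leaves the utility of $S$ unchanged and increases no other utility. The translation therefore maps $E_0(S)$ into $E_t(S)$. It multiplies the density of $\xi$ by $e^{-t|S\cap Z|}$, so
$$\Pr[E_t(S)]\ge e^{-t|S\cap Z|}\Pr[E_0(S)].$$

For fixed $\xi$, the function $t\mapsto\min\{U(p_t),\Lambda\}$ is continuous, piecewise linear and nonincreasing. Its slope is $-\sigma|S\cap Z|$ whenever $\xi\in E_t(S)$. Hence
$$G(p_0)-G(p_1)\ge\sigma\sum_S|S\cap Z|\int_0^1\Pr[E_t(S)]\,dt\ge\sigma\sum_S\big(1-e^{-|S\cap Z|}\big)\Pr[E_0(S)].$$
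The result follows from $1-1/e\ge1/2$. ∎

**The random forest.** Let $\Gamma$ be a vector space over $\mathbf F_2$ with $N$ elements. Its $\nu=N-1$ nonzero elements are the bidders. A *tree of height $H$* is a map $f$ from the binary strings of length less than $H$ to $\Gamma$. The leaves are the strings $z$ of length $H-1$, and $z_{<d}$ denotes the first $d-1$ bits of $z$. If bidder $i$ holds the tree $f_i$, the *labels* of a leaf $z$ are
$$a^i_d(z)=f_i(z_{<d})+z_d\,i\quad(d<H),\qquad a^i_H(z)=f_i(z).$$

For $\theta\in\{0,1\}$, the distribution $\mathcal F^H_\theta$ is defined as follows. Draw $h_1,\dots,h_H\in\Gamma$ and a *planted leaf* $z^i$ for each bidder, all uniformly and independently. Set
$$f_i(z^i_{<d})=h_d+(1+z^i_d)\,i\quad(d<H),\qquad f_i(z^i)=h_H+\theta i.$$
All other entries are uniform and independent. Bidder $i$ sees only $f_i$. The forest has three properties.

- **(F1)** If $\theta=1$, then $a^i_d(z^i)=h_d+i$ for every $d$.
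- **(F2)** If $\theta=0$, every leaf $z$ has $a_d^i(z)=h_d$ for some $d$. Take the first position at which $z$ differs from $z^i$, or $d=H$ if $z=z^i$.
- **(F3)** For each $i$ and $\theta$, the tree $f_i$ is uniform and independent of $z^i$. Indeed, given $z^i$, the entries on the planted path are fixed translates of $h_1,\dots,h_H$.

The *advantage* of a protocol with a one-bit output is its probability of answering 1 under $\mathcal F_1^H$, minus that probability under $\mathcal F_0^H$.

**Lemma B.2.** *If $H\ge T\kappa+1$, every $T$-round protocol with $B$-bit messages has advantage at most $2T\sqrt{\nu B/2^\kappa}$.*

*Proof.* We use induction on $T$. With no rounds, the advantage is zero. For $T\ge1$, we may fix the randomness and assume that the protocol is deterministic.

Let $t_i$ be the restriction of $f_i$ to strings of length less than $\kappa$. Let $c_i$ be the first $\kappa$ bits of $z^i$, and let $X_i$ be the subtree of $f_i$ rooted at $c_i$. Write $R=(t_i,c_i)_i$ and $X=(X_i)_i$. The construction has the following properties.

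- $X$ has law $\mathcal F_\theta^{H-\kappa}$.
- $R$ is independent of $X$, and its law does not depend on $\theta$.
- Given $(R,X)$, the other subtrees rooted at strings of length $\kappa$ are independent and uniform.

So, given $(R,X)$, the first-round messages $y_i$ are independent, with laws of the form $P_i(\cdot\mid t_i,c_i,X_i)$. Let $Q_i(\cdot\mid t_i)$ be the law of the message of $i$ when all its $2^\kappa$ subtrees $Y_c$ are independent and uniform.

By (F3), the variables $t_i,c_i,X_i$ are independent and uniform. Computing mutual information for a uniform tree, we obtain
$$\mathbf E\,\mathrm{KL}(P_i\,\|\,Q_i)=2^{-\kappa}\sum_cI(y_i;Y_c\mid t_i)\le2^{-\kappa}I\big(y_i;(Y_c)_c\mid t_i\big)\le2^{-\kappa}B\ln2.$$
The first inequality holds because the $Y_c$ are independent given $t_i$.

Now draw each $y_i$ independently from $Q_i$ in place of $P_i$. Relative entropy adds over independent coordinates. By Pinsker's inequality, this changes the law of $(R,X,y)$ by at most $\Delta=\sqrt{\nu B/2^\kappa}$ in total variation, for either value of $\theta$.

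This yields a protocol with $T-1$ rounds on input $X$. The bidders publicly sample $R$ and the messages $y_i\sim Q_i(\cdot\mid t_i)$. Each bidder privately samples its other subtrees uniformly, conditioned on its first message being $y_i$. It chooses them arbitrarily if that event is impossible. The bidders then run rounds $2,\dots,T$ of the original protocol.

In the original execution, the other subtrees have exactly this conditional law given $(R,X,y)$, independently across bidders. The two protocols' probabilities of answering 1 therefore differ by at most $\Delta$ under each $\theta$. By induction, the original advantage is at most $2(T-1)\Delta+2\Delta$. ∎

**Lemma B.3.** *Let $H=(T+1)\kappa+1$. Build a market from a forest of height $H$, so that $v_i$ depends only on $i$ and $f_i$, and any additional bidders have zero valuations. Let $U\ge2\alpha$ be an integer, and suppose that:*

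- *$H,\nu,U\le B$;*
- *$\mathrm{OPT}\ge U$ when $\theta=1$, and $W\le U/(2\alpha)$ when $\theta=0$;*
- *for each $\theta$, the market belongs to a class $\mathcal C$ with probability greater than $1/2$.*

*Then no $T$-round protocol with $B$-bit messages achieves ratio $\alpha$ on $\mathcal C$ with probability $1/B$.*

*Proof.* Given such a protocol, we add one round. Each of the $\nu$ bidders reports a nonnegative number, capped at $U$ and rounded up to a multiple of $1/(2\nu)$. There are at most $2B^2+1\le2^B$ possible reports, where we use $B\ge H>\kappa$. The total rounding error is at most $1/2$.

Suppose the protocol outputs prices $p$. Bidder $i$ reports $u_i(p)$. The other terms of $\mathscr D(p)$ are nonnegative and known to the seller. The seller adds them to the reports and answers 1 if the total is at least $U$. When $\theta=1$ it always answers 1, since $\mathscr D(p)\ge\mathrm{OPT}\ge U$. When $\theta=0$ and the prices are $\alpha$-approximate, the total is at most $U/2+1/2<U$.

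Suppose instead that the protocol outputs a fractional allocation. Each bidder reports the value of its share, and the seller answers 1 if the total is at least $U/\alpha$. When $\theta=0$, the total is at most $U/(2\alpha)+1/2<U/\alpha$. When $\theta=1$ and the allocation is $\alpha$-approximate, the seller answers 1.

In both cases the advantage exceeds $1/(2B)$. But $2^\kappa\ge16B^6$, so Lemma B.2 bounds it by
$$2(T+1)\sqrt{\nu B/2^\kappa}\le2B\sqrt{B^2/(16B^6)}=\frac1{2B}.$$
This is a contradiction. ∎
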